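\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\medskipamount
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathcal B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{A Converse to Sunada's Theorem for Teichm\"uller Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Sunada's theorem for a class of hyperbolic surfaces with cusps. Let $\Gamma$ be a non-cocompact Fuchsian lattice whose traces are algebraic integers, and assume that some Galois conjugation shrinks all large traces by a definite factor. This holds for all non-arithmetic Teichm\"uller curves and their finite covers, and for a dense subset of every moduli space of punctured surfaces of positive dimension. We show that a lattice has the same length spectrum as $\Gamma$ if and only if the two arise from Sunada's construction, and we classify the lattices having the same set of lengths as $\Gamma$. In particular, a non-arithmetic Hecke triangle group is determined up to conjugacy by its set of traces. We also find all linear relations among the twisted length spectra of non-arithmetic Teichm\"uller curves.
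\end{abstract}

\maketitle

\section{Introduction}

The extent to which a hyperbolic surface is determined by the lengths of its closed geodesics has been studied since the discovery of the Selberg trace formula. Wolpert \cite{wolpert} showed that a generic closed surface is determined up to isometry, and in 1980 Vign\'eras \cite{vigneras} used orders in quaternion algebras to exhibit surfaces which are not. Five years later Sunada \cite{sunada} found a construction which requires no arithmetic at all. We will be concerned with the following form of his theorem.

\begin{theorem}[Sunada]\label{theorem:sunada}
Let $\Delta$ be a discrete group of isometries of the hyperbolic plane of finite coarea, and let $\Gamma_1,\Gamma_2$ be orientation preserving subgroups of finite index. If every element of $\Delta$ has as many fixed points on $\Delta/\Gamma_1$ as on $\Delta/\Gamma_2$, then $\Gamma_1$ and $\Gamma_2$ have the same length spectrum.
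\end{theorem}

This paper is about the converse: given a lattice $\Gamma_1$, does Theorem \ref{theorem:sunada} account for every lattice with the same length spectrum? There are two separate difficulties. One must find the group $\Delta$, and so prove that the lattices are commensurable. One must then recover the number of fixed points of an individual element of $\Delta$, although the spectrum only records a sum over all of the conjugacy classes of a given length. For arithmetic surfaces the question of commensurability was settled in \cite{reid}.

\begin{theorem}[Reid]
Closed arithmetic hyperbolic surfaces with the same length spectrum are commensurable.
\end{theorem}

Whether arithmeticity can be dropped is a well known problem; see \cite{reid-survey}. The converse to Sunada's theorem fails for arithmetic surfaces \cite{chen}, although Katz and McReynolds \cite{katz} have recently obtained a converse to the construction of Vign\'eras for certain congruence surfaces. Pesce \cite{pesce} proved a converse for generic Riemannian metrics invariant under a given group. For non-arithmetic lattices with a modular embedding, Kucharczyk \cite{kucharczyk} proved a rigidity theorem whose hypothesis is an isomorphism respecting congruence subgroups. Generic methods say nothing about the spectra of these lattices, whose mean length multiplicities can grow exponentially \cite{bcdt}.

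Our results apply to a class of lattices defined by a condition on traces. Let $\sigma$ be an automorphism of the field $\C$. We call a lattice $\Gamma\subset\SL_2(\R)$ \textit{$\sigma$-contracting} if its traces are algebraic integers and
\[
\limsup_{t\in\tr\Gamma,\ |t|\to\infty}\frac{|\sigma(t)|}{|t|}<1,
\]
and \textit{contracting} if it is $\sigma$-contracting for some $\sigma$. In Section \ref{section:contracting} we show that this class contains all non-cocompact, non-arithmetic lattices with a modular embedding. It therefore contains the groups of all non-arithmetic Teichm\"uller curves and all non-arithmetic triangle groups with a cusp. We also show that it is dense in the moduli spaces of punctured surfaces. A non-cocompact contracting lattice is non-arithmetic, so by a theorem of Margulis \cite{margulis} it has finite index in its commensurator $\Delta\subset\PGL_2(\R)$. Write $\Delta^+=\Delta\cap\PSL_2(\R)$.

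In Sections \ref{section:chains} and \ref{section:simple} we study closed geodesics which make many long excursions into a cusp. Their main result is that lengths of the least possible multiplicity are plentiful:

\begin{theorem}\label{theorem:simple}
Let $\Delta$ be the commensurator of a non-cocompact contracting lattice. Every coset of every finite index subgroup of $\Delta^+$ contains a hyperbolic element $g$ such that each hyperbolic element of $\Delta^+$ with the same length as $g$ is conjugate in $\Delta$ to $g$ or $g^{-1}$.
\end{theorem}

In Section \ref{section:converse} we deduce the converse to Sunada's theorem, together with its analog for sets of lengths. Let $\chi_\Gamma(\delta)$ denote the number of fixed points of $\delta\in\Delta$ on $\Delta/\Gamma$.

\begin{theorem}\label{theorem:main}
Let $\Gamma_1$ be a non-cocompact contracting lattice with commensurator $\Delta$, and let $\Gamma_2$ be an arbitrary lattice.
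\begin{enumerate}
\item The two lattices have the same length spectrum if and only if, after conjugating $\Gamma_2$ by an isometry, $\Gamma_2\subset\Delta$ and $\chi_{\Gamma_1}=\chi_{\Gamma_2}$.
\item The two lattices have the same length set if and only if, after conjugating $\Gamma_2$ by an isometry, $\Gamma_2\subset\Delta$ and $\chi_{\Gamma_1},\chi_{\Gamma_2}$ vanish on the same elements.
\end{enumerate}
\end{theorem}

The sufficiency of the condition in (2) is due to Leininger, McReynolds, Neumann and Reid \cite{lmnr}. One consequence of its necessity is that a non-arithmetic Hecke triangle group is determined up to conjugacy by its set of traces. By contrast, Lakeland \cite{lakeland} showed that the modular group shares its trace set with infinitely many subgroups of finite index.

In Section \ref{section:twisted} we turn to spectra twisted by finite dimensional representations and determine all linear relations among them. Our arguments need both a cusp and a contracting conjugation. They do not settle the converse to Sunada's theorem, or the question of commensurability, for general non-arithmetic surfaces.

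\section{Notation}\label{section:notation}

We collect here the conventions which will be in force for the rest of the paper.

Let $\HH$ be the upper half-plane and $G=\PGL_2(\R)$ its isometry group. A \textit{lattice} is a discrete subgroup of $\SL_2(\R)$ of finite covolume which contains $-1$. We use the same letter for its image in $G$, where conjugacy classes and centralizers are taken. The length $\ell(\gamma)$ of a hyperbolic element satisfies $|\tr\gamma|=2\cosh(\ell(\gamma)/2)$. The \textit{length set} of $\Gamma$ is the set of lengths of all its hyperbolic elements. Its \textit{length spectrum} is the multiset of lengths of its primitive hyperbolic conjugacy classes. Only finitely many traces of $\Gamma$ lie in any bounded interval.

We write $\|\gamma\|$ for the operator norm, so that $\|\gamma\|=e^{d(i,\gamma i)/2}$ on $\SL_2(\R)$, and we apply $\sigma$ to matrices entry by entry. A lattice $\Gamma$ contains a basis $\gamma_1,\dots,\gamma_4$ of $M_2(\R)$. If its traces are algebraic integers, then they lie in a number field $F$, because $\Gamma$ is finitely generated. In that case the additive span $\Z[\Gamma]\subset M_2(\R)$ is finitely generated, since $X\mapsto(\tr X\gamma_j)_j$ embeds it in $\mathcal O_F^4$.

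Set
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
w(c)=\begin{pmatrix}0&-1/c\\c&0\end{pmatrix},\qquad
D(r)=\begin{pmatrix}r&0\\0&1\end{pmatrix}.
\]
For each cusp $a$ of $\Gamma\backslash\HH$ fix $\tau_a\in\SL_2(\R)$ such that $\tau_a\infty$ represents $a$ and has stabilizer $\pm\tau_au(\Z)\tau_a^{-1}$. A \textit{connection} from $a$ to $a'$ is a matrix $b\in\tau_a^{-1}\Gamma\tau_{a'}$ whose lower left entry $c=c(b)$ is non-zero. It factors uniquely as $b=u(x)w(c)u(y)$, with $x=b\infty$ and $y=-b^{-1}\infty$, and we put
\[
\alpha(b)=\sigma(x)-x,\qquad \beta(b)=\sigma(y)-y.
\]
The \textit{class} of $b$ consists of $a$, $a'$ and the double coset $\pm u(\Z)bu(\Z)$. It determines $|c|$, $\alpha$ and $\beta$. The numbers $|c(b)|$ are bounded away from zero, and there are $O(X^2)$ classes with $|c(b)|\le X$ \cite[Section 2.6]{iwaniec}.

\section{Contracting lattices}\label{section:contracting}

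Being $\sigma$-contracting is a commensurability invariant. Indeed, if $\Gamma'$ is commensurable with $\Gamma$, then there is an $e\geq 1$ such that $\gamma^e\in\Gamma$ for all $\gamma\in\Gamma'$, and $\tr\gamma^e$ is a monic integral polynomial of degree $e$ in $\tr\gamma$. The squares of the traces of a non-cocompact arithmetic lattice are rational, so no such lattice is contracting.

\subsection{Two families of examples}

Let $\Gamma$ be a non-cocompact lattice and let $K$ be its invariant trace field. This is the field generated by the squares of the traces of any subgroup of finite index. We say that $\Gamma$ has a \textit{modular embedding} if $K$ is totally real and a finite index subgroup of $\Gamma$ is conjugate to a group $\Gamma_0\subset\SL_2(\mathcal O_K)$ with the following property: for each embedding $\sigma$ of $K$ there is a holomorphic or antiholomorphic map $\varphi_\sigma:\HH\to\HH$ with $\varphi_\sigma\circ\gamma=\sigma(\gamma)\circ\varphi_\sigma$ for all $\gamma\in\Gamma_0$. Such a lattice is arithmetic if and only if $K=\Q$.

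\begin{example}
Triangle groups have modular embeddings by a theorem of Cohen and Wolfart \cite{cohen-wolfart}. The Veech groups of Teichm\"uller curves are never cocompact, and have modular embeddings by theorems of McMullen \cite{mcmullen-hilbert} and M\"oller \cite{moller}.
\end{example}

The next proposition is a uniform version of an inequality of Schmutz Schaller and Wolfart \cite{schaller-wolfart}.

\begin{proposition}\label{proposition:modular}
If $\Gamma$ has a modular embedding and $\sigma$ is non-trivial on $K$, then $\Gamma$ is $\sigma$-contracting.
\end{proposition}

\begin{proof}
The map $\varphi_\sigma$ is not an isometry, since otherwise $\sigma$ would fix the square of every trace of $\Gamma_0$. By the Schwarz--Pick lemma the $\Gamma_0$-invariant function $\|d\varphi_\sigma\|$ is everywhere less than $1$. There is a compact subset of $\Gamma_0\backslash\HH$ in which every closed geodesic spends a definite length. Hence there is an $\varepsilon>0$ such that $\varphi_\sigma$ maps a period of the axis of any hyperbolic $\gamma\in\Gamma_0$ to a path of length at most $\ell(\gamma)-\varepsilon$. It follows that $|\sigma(\tr\gamma)|\le2\cosh((\ell(\gamma)-\varepsilon)/2)$.
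\end{proof}

\begin{proposition}\label{proposition:dense}
Contracting lattices are dense in the Teichm\"uller space of every punctured surface of negative Euler characteristic other than the thrice punctured sphere.
\end{proposition}

\begin{proof}
Fix an ideal triangulation without self-folded triangles. The shear coordinates $(z_e)$ identify Teichm\"uller space with a rational linear subspace $V$, on which no coordinate vanishes identically. Put $s_e=e^{z_e/2}$. The trace of a closed geodesic crossing the edges $e_1,\dots,e_m$ is
\[
t=\tr\prod_{j=1}^m\begin{pmatrix}s_{e_j}&0\\0&s_{e_j}^{-1}\end{pmatrix}T_j,
\]
where each $T_j$ is $u(1)$ or its transpose, and both occur \cite{fock}.

Let $\eta=1+\sqrt2$. Take $s_e=\eta^{v_e/q}$, where $q$ is an odd prime and $v$ is an integral point of $V$ with no coordinate divisible by $q$. Such structures are dense, and their traces are algebraic integers. Choose $\sigma$ with $\sigma(\eta^{1/q})=e^{2\pi i/q}\eta^{1/q}$.

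Declare $j<j+1$ or $j>j+1$ according to the value of $T_j$. This generates a partial order on $\Z/m\Z$. Expanding the product gives $t=\sum_Ip(I)$, a sum of positive monomials indexed by the order ideals $I$, and $\sigma(t)=\sum_I\omega(I)p(I)$ with $|\omega(I)|=1$. Adding or removing one element of $I$ multiplies $p(I)$ by some $s_e^{\pm2}$ and $\omega(I)$ by a non-trivial $q$th root of unity.

Fix a maximal element $j$. If $j\in I$, let $I^*=I\setminus\{j\}$. Otherwise obtain $I^*$ by adding a minimal element of $\{i: i\le j\}\setminus I$. As $\{i:i\le j\}$ is the union of two totally ordered sets, the map $I\mapsto I^*$ is at most three-to-one. For a suitable $\zeta$ of modulus one,
\[
t-|\sigma(t)|=\frac12\sum_Ip(I)|\omega(I)-\zeta|^2
\gg\sum_Ip(I)|\omega(I)-\omega(I^*)|^2\gg t,
\]
with constants independent of the geodesic.
\end{proof}

\subsection{Elements with a large conjugate}

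For the rest of this section $\Gamma$ is $\sigma$-contracting. If $b$ is a connection, then $\tr(u(m)bu(1)b^{-1})=2-mc(b)^2$ is a trace of $\Gamma$ for every $m\in\Z$. Therefore
\begin{equation}\label{equation:strict}
|\sigma(c(b))|<|c(b)|.
\end{equation}

By a \textit{pattern} we mean a map
\[
m=(m_1,\dots,m_l)\longmapsto\gamma(m)=\gamma_0p_1^{m_1}\gamma_1\cdots p_l^{m_l}\gamma_l,
\]
where $l\ge0$, the $\gamma_j$ lie in $\Gamma$, and each $p_j$ is one of the elements $\tau_au(1)\tau_a^{-1}$. The entries of $\gamma(m)$ are multilinear, that is, of degree at most one in each variable. We always take the $m_j$ to be non-zero integers, and write $\langle m\rangle=\prod|m_j|$. The following lemma is closely related to McMullen's analysis of the Galois conjugates of matrix entries in Veech groups \cite{mcmullen-heights}.

\begin{lemma}\label{lemma:patterns}
For each $\varepsilon>0$ there are a constant $C$ and finitely many patterns such that every $\gamma\in\Gamma$ with $\|\sigma\gamma\|\ge\varepsilon\|\gamma\|$ is a value $\gamma(m)$ of one of the patterns, with $\langle m\rangle\le C\|\gamma\|$.
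\end{lemma}

\begin{proof}
All traces satisfy $|\sigma(t)|\ll1+|t|$. Pairing with a basis of $M_2(\R)$ contained in $\Gamma$ shows that $\|\sigma\gamma\|\ll\|\gamma\|$ on $\Gamma$.

Choose an invariant family of horoballs which avoid $i$, are at mutual distance at least $1$, and have cocompact complement $\Omega$. We claim that the length of $[i,\gamma i]\cap\Omega$ is bounded for $\gamma$ as in the statement. If not, then for arbitrarily large $s$ one of these segments visits $\Omega$ at times $t_1<\dots<t_s$ with gaps at least $s$. Choose $g_j\in\Gamma$ with $g_ji$ at bounded distance from the $j$th of these points. For $j<k$ set
\[
A_{jk}=e^{(t_j-t_k)/2}g_j^{-1}g_k,\qquad B_{jk}=e^{(t_j-t_k)/2}\sigma(g_j^{-1}g_k).
\]
Then $\|A_{jk}\|\asymp1$ and $\|B_{jk}\|\ll1$. The factorization $\gamma=g_j(g_j^{-1}g_k)(g_k^{-1}\gamma)$ shows that $\|B_{jk}\|\gg\varepsilon$ as well.

By Ramsey's theorem and compactness we may choose indices $j<k<l$, along a sequence $s\to\infty$, so that the three pairs indexed by $jk$, $kl$ and $jl$ tend to a common limit $(A,B)$. Since $A_{jl}=A_{jk}A_{kl}$, and likewise for $B$, both $A$ and $B$ are non-zero idempotents of determinant zero. They thus have trace $1$. The traces $t$ of the elements $g_j^{-1}g_k$ then tend to infinity with $\sigma(t)/t\to1$, a contradiction.

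The segment $[i,\gamma i]$ therefore crosses a bounded number of horoballs, and its remaining pieces have bounded length. A crossing of length $d_j$ begins and ends within bounded distance of points $h_ji$ and $h_jp_j^{m_j}i$, where $h_j\in\Gamma$ and $|m_j|\ll e^{d_j/2}$. The remaining pieces correspond to elements of a fixed finite subset of $\Gamma$. Omitting the factors with $m_j=0$, we obtain the desired expression, since $\prod e^{d_j/2}\le\|\gamma\|$.
\end{proof}

\begin{lemma}\label{lemma:sparse}
For each $\varepsilon>0$ there are $\delta\in(0,1)$ and $C$ such that for every $\alpha\in\C$,
\[
\sum|c(b)|^{-1+\delta}\le C,
\]
the sum being over the classes of connections with $|\sigma(c(b))|\ge\varepsilon|c(b)|$ and $\alpha(b)=\alpha$.
\end{lemma}

\begin{proof}
Represent each class by a matrix with $x,y\in[0,1)$, so that $\|b\|\asymp|c(b)|$ and $\|\sigma b\|\gg\|b\|$. By Lemma \ref{lemma:patterns}, $b=\tau_a^{-1}\gamma(m)\tau_{a'}$ for one of finitely many patterns, with $\langle m\rangle\ll|c(b)|$. It suffices to bound $\sum\langle m\rangle^{-1+\delta}$ for a fixed pattern. We may assume that a fixed coordinate $m_j$ has the largest absolute value, and that this value is large.

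Fix the other coordinates and write $b=b_1u(m_j)b_2$. The entry $c(b)$ equals $c(b_1)c(b_2)m_j+O(\langle m\rangle/|m_j|)$, so $b_1$ and $b_2$ must be connections. With $c_1=c(b_1)$ and a constant $v$ we have $b\infty=b_1\infty-1/(c_1^2(m_j+v))$, whence
\[
\alpha(b)=\alpha(b_1)+\frac1{c_1^2(m_j+v)}-\frac1{\sigma(c_1)^2(m_j+\sigma(v))}.
\]
By \eqref{equation:strict} this function of $m_j$ is not constant, so at most two values of $m_j$ occur. Since $|m_j|\ge\prod_{i\ne j}|m_i|^{1/l}$, our sum is at most
\[
2\sum\prod_{i\neq j}|m_i|^{-(1-\delta)(1+1/l)},
\]
which converges for small $\delta$.
\end{proof}

\section{The traces along a chain}\label{section:chains}

A \textit{chain} in a lattice is a sequence of connections $b_i=u(x_i)w(c_i)u(y_i)$, indexed by $i\in\Z/k\Z$, with $b_i$ going from a cusp $a_i$ to a cusp $a_{i+1}$. For $n\in\Z^k$ set
\[
g(n)=u(n_1)b_1u(n_2)b_2\cdots u(n_k)b_k,\qquad z_i=y_{i-1}+n_i+x_i.
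\]
We say that $g(n)$ \textit{represents} the element $\tau_{a_1}g(n)\tau_{a_1}^{-1}$ of the lattice. Multiplying out $\prod u(z_i)w(c_i)$ gives, for $k\geq 3$,
\begin{equation}\label{equation:trace}
P(n):=\tr g(n)=\prod_ic_iz_i\cdot\sum_M\prod_{i\in M}\frac{-1}{c_i^2z_iz_{i+1}},
\end{equation}
where $M$ runs over the subsets of $\Z/k\Z$ containing no two consecutive elements. The numbers
\[
\theta_i=\sigma(z_i)-z_i=\beta(b_{i-1})+\alpha(b_i)
\]
do not depend on $n$. We call the chain \textit{skew} if none of them is zero.

Throughout this section $\Gamma$ and $\Gamma'$ are $\sigma$-contracting lattices, and we fix a skew chain of length $k\ge4$ in $\Gamma$. Let $A$ be a sufficiently large integer, depending on these data, and let the integer $N$ tend to infinity. Put
\[
N_i=N^{A^i},\qquad\B=\{n\in\Z^k:N_i\le n_i<2N_i\text{ for }1\le i\le k\}.
\]
We will show that for almost all $n\in\B$ the single number $P(n)$ remembers the whole chain.

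Let $P_i(n_1,\dots,n_i)$ be the coefficient of $n_{i+1}\cdots n_k$ in $P$, and let $R_i=\sigma(P_i)/P_i$. The polynomial $P$ is multilinear with coefficients in $\mathcal O_F$ and leading coefficient $\prod c_i\ne0$. On $\B$ we therefore have $|P_i|\asymp|\sigma(P_i)|\asymp N_1\cdots N_i$, every conjugate of $P_i$ is $O(N_i^2)$, and
\begin{equation}\label{equation:approximation}
R_k=R_i+O(1/N_{i+1})\qquad(i<k).
\end{equation}
Write $P_i=P_{i-1}\cdot(n_i+v_i)$, where $v_i$ is a rational function of $n_1,\dots,n_{i-1}$. By \eqref{equation:trace}, $\sigma(v_i)-v_i=\theta_i+o(1)$ on $\B$. This is non-zero, so $R_i\ne R_{i-1}$ and
\begin{equation}\label{equation:recover}
n_i=-v_i+(\sigma(v_i)-v_i)\frac{R_{i-1}}{R_i-R_{i-1}}.
\end{equation}
We will use Liouville's inequality in the following form: when $A$ is large, an algebraic integer in $F\sigma(F)$ which is $O(N_i^{10}/N_{i+1})$, and all of whose conjugates are $O(N_i^{10})$, is zero.

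\begin{lemma}\label{lemma:injective}
The polynomial $P$ is injective on $\B$.
\end{lemma}

\begin{proof}
Suppose that $P(n)=P(\tilde n)$. Clearing denominators in \eqref{equation:approximation} and applying Liouville's inequality gives $R_i(n)=R_i(\tilde n)$ for all $i$. Now apply \eqref{equation:recover} inductively.
\end{proof}

\begin{lemma}\label{lemma:lines}
Let $U,V\in\C$, and let $E$ be the set of integers $0\le m<N$ for which $Um+V=P(n(m))$ with $n(m)\in\B$. After at most $\sqrt N$ elements are removed from $E$, the points $n(m)$ lie on a line parallel to a coordinate axis. This holds for all large $N$, uniformly in $U$ and $V$.
\end{lemma}

\begin{proof}
We may assume that $|E|>\sqrt N$. Consider the matrix with rows $(1,m,R_i,mR_i)$, where $m\in E$ and $R_i$ is evaluated at $n(m)$. For $i=k$ it has rank at most $3$, since $(Um+V)R_k=\sigma(U)m+\sigma(V)$. For $i<k$ its $4\times4$ minors are then $O(N^2/N_{i+1})$ by \eqref{equation:approximation}. Multiplying a minor by the four relevant values of $P_i$ and applying Liouville's inequality, we see that it vanishes.

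Hence each $R_i(n(m))$ agrees, with at most one exception, with a rational function of $m$ of degree at most one. Remove these exceptions. By \eqref{equation:recover} we now have $n_i(m)=f_i(m)$ on $E$, where the $f_i$ are rational functions of bounded degree.

We claim that the $f_i$ are polynomials. Write $f_i=p/q$ in lowest terms, of degree $e$. The linear equations $p(m)=n_i(m)q(m)$ at $2e+1$ points of $E$ determine $(p,q)$ up to a scalar. By Cramer's rule we may take $p$ and $q$ to have integer coefficients of size $N^{O(1)}$. If $q$ is not constant, then the resultant of $p$ and $q$ is a non-zero integer of size $N^{O(1)}$ which is divisible by $q(m)$ for all $m\in E$. The divisor bound gives $|E|\le N^{o(1)}$, a contradiction.

It follows that $P(f_1,\dots,f_k)=Um+V$ identically. Let $I$ be the set of $i$ for which $f_i$ is not constant. The coefficient of $\prod_{i\in I}n_i$ in $P$, evaluated at the constants $f_i$ with $i\notin I$, has size $\asymp\prod_{i\notin I}N_i$ and so is non-zero. Comparing degrees gives $\sum_{i\in I}\deg f_i\le1$, as required.
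\end{proof}

Let $n\in\B$. A \textit{partner} of $g(n)$ in $\Gamma'$ is a product $g'(m)=u(m_1)b_1'\cdots u(m_k)b_k'$, formed from a chain of length $k$ in $\Gamma'$, for which there are rational numbers $r_i$ with $0<|r_i|\le N_i$ and
\begin{equation}\label{equation:partner}
z_i=r_iz_i',\qquad (c_i')^2=r_ir_{i+1}c_i^2\qquad(i\in\Z/k\Z).
\end{equation}
Here primes denote the quantities attached to $g'(m)$.

The proof of the next proposition uses a theorem of Erd\H os \cite{erdos}: a subset of $\{1,\dots,N\}^r$ which contains no product of $r$ three-element sets has $O(N^{r-3^{1-r}})$ elements. We call such a product a \textit{grid}.

\begin{proposition}\label{proposition:partners}
For all but $o(|\B|)$ of the points $n\in\B$, every element of $\Gamma'$ with trace $\pm P(n)$ is, up to sign and inversion, conjugate in $\Gamma'$ to an element represented by a partner of $g(n)$.
\end{proposition}

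\begin{proof}
Let $\gamma'\in\Gamma'$ have trace $P(n)$. Conjugate it so that its axis meets a fixed compact set. Then $\|\gamma'\|\asymp|P(n)|\asymp|\sigma(P(n))|\ll\|\sigma\gamma'\|$. By Lemma \ref{lemma:patterns}, $\gamma'=\gamma(m)$ with $\langle m\rangle\le C|P(n)|$, where $C$ and the finite list of patterns do not depend on $A$ or $N$.

Fix one of these patterns, with $l$ variables, and put $P'(m)=\tr\gamma(m)$. We assume that $A>2l$. Call $m$ \textit{matched} if $P'(m)\in P(\B)$ and $\langle m\rangle\le C|P'(m)|$. A matched point satisfies
\begin{equation}\label{equation:size}
\langle m\rangle\asymp|P'(m)|\asymp|\B|,
\end{equation}
and by Lemma \ref{lemma:injective} it determines a point $n(m)\in\B$.

We first discard a small set of matched points. Partition the non-zero integers into the singletons of absolute value at most $N$ and the intervals $\pm(jN,(j+1)N]$ with $j\ge1$. Call a product of $l$ such sets a \textit{cell}. The cells containing a matched point have $O(|\B|(\log N)^l)$ points in total.

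Fix such a cell and let $J$ be the set of directions in which it has length $N$. This set is non-empty by \eqref{equation:size}. On each line of the cell in a direction $j\in J$, discard the exceptional points of Lemma \ref{lemma:lines}. Then discard those remaining matched points which lie in no $|J|$-dimensional grid of remaining matched points. The set discarded in the second step contains no grid. By the theorem of Erd\H os, the two steps remove at most a proportion $N^{-\kappa}$ of the cell, for some fixed $\kappa>0$. Altogether we have discarded $o(|\B|)$ points $m$, and we exclude the corresponding points $n(m)$.

Now let $m$ be a surviving point, and consider a grid through it. The slope of $P'$ along a line of the grid is non-zero, since otherwise we would have $|P'|\ll\langle m\rangle/N$ there, contrary to \eqref{equation:size}. So along each line exactly one coordinate of $n(\cdot)$ varies, and it takes three distinct values. Label the line by the index of that coordinate.

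Two parallel lines in a common coordinate plane have the same label. For suppose that the labels were $i\ne i'$. Of the three pairs of corresponding points, at most one has images agreeing in the coordinate $i$, and at most one has images agreeing in the coordinate $i'$. The images of the remaining pair differ in two coordinates, although the pair lies on a line. Thus the label depends only on the direction. Let $J_i\subset J$ be the set of directions with label $i$.

On the grid, $n_i$ depends only on the variables in $J_i$. Interpolate it by a multilinear polynomial $f_i$ in these variables, using a subgrid through $m$ with two points in each direction. Keeping the variables outside $J$ fixed, we obtain an identity of multilinear polynomials
\begin{equation}\label{equation:identity}
P'=P(f_1,\dots,f_k).
\end{equation}

The coefficient of $\prod_{j\in J}m_j$ on the left is $O(N^l)$, and it is non-zero by \eqref{equation:size}. On the right it is the product of a number of size $\asymp\prod_{J_i=\emptyset}N_i$ with the coefficients of $\prod_{j\in J_i}m_j$ in those $f_i$ for which $J_i\ne\emptyset$. The latter are non-zero rational numbers with denominators at most $N^{|J_i|}$. Since $A>2l$, no $J_i$ is empty.

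Absorb the fixed variables into the constant factors of the pattern. After a conjugation in $\Gamma'$, the element $\gamma(m)$ is represented by a product $\prod_{j\in J}u(m_j)b_j'$. The leading coefficient of its trace is the product of the lower left entries of the $b_j'$. These matrices therefore form a chain, and $P'$ has an expansion of the form \eqref{equation:trace}.

We claim that each $J_i$ is a singleton. Otherwise $J$ is a cycle of length at least $5$, divided into two parts $J_i$ and $J\setminus J_i$ of size at least $2$. Arrange the coefficients of $P'$, as a polynomial in the $z_j'$, in a matrix whose rows and columns are indexed by the sets of variables omitted from the two parts. By \eqref{equation:identity} this matrix has rank at most $2$. By \eqref{equation:trace} it is the direct sum of a non-zero block indexed by even sets and a block indexed by odd sets. The odd block thus has rank at most $1$.

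Among its entries indexed by singletons, the non-zero ones correspond exactly to the edges of the cycle joining the two parts. These edges must then form a complete bipartite graph. Their number is even and positive, and the cycle contains no $4$-cycle, so they are the two edges at a single vertex. That vertex is then an entire part, a contradiction.

Thus $|J|=k$, and each $f_i$ is an affine function of one variable. Its slope $r_i$ is rational, with $0<|r_i|\le N_i$. The expansion \eqref{equation:trace} has no terms of degree $k-1$ in the $z_i$, so \eqref{equation:identity} forces $z_i=r_iz_j'$, where $J_i=\{j\}$. The terms of degree $k-2$ show that $i\mapsto j$ preserves adjacency in the cycle, and they give the second relation in \eqref{equation:partner}. Inversion reverses a chain and changes the signs of the $z_j'$. After a cyclic permutation and possibly an inversion, we have obtained a partner.
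\end{proof}

\section{Simple lengths}\label{section:simple}

Let $\Gamma$ and $\Gamma'$ be $\sigma$-contracting, with $\Gamma$ non-cocompact. Conjugate $\Gamma$ so that $\infty$ has stabilizer $\pm u(\Z)$, and take $\tau=1$ at this cusp. Our strategy is as follows. A partner determines a closed walk in $G/\Gamma'$. We show that for most long chains this walk is confined to a fixed finite set. We then choose the chain so that it would drive every point with an infinite $\Gamma$-orbit out of that set.

\subsection{Confining the partners}

\begin{lemma}\label{lemma:alphabet}
There is a finite generating set $S$ of $\Gamma$, consisting of connections from $\infty$ to $\infty$, such that every chain with entries in $S$ is skew.
\end{lemma}

\begin{proof}
The Zariski closure of $\{(\gamma,\sigma\gamma):\gamma\in\Gamma\}$ in $\SL_2\times\SL_2$ maps onto both factors. Were it a proper subgroup, its Lie algebra would be the graph of an automorphism, and $\sigma$ would fix the squares of all traces. So it is the whole product.

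Let $\gamma_0=1,\gamma_1,\dots,\gamma_s$ generate $\Gamma$, and take $S=\{\gamma\gamma_0,\dots,\gamma\gamma_s\}$. We need $c(\gamma\gamma_i)\ne0$, and we need the numbers
\[
\gamma\gamma_i\infty-(\gamma\gamma_j)^{-1}\infty
\]
not to be fixed by $\sigma$. Each of these numbers is a non-constant rational function of $\gamma\in\SL_2$, as one sees on replacing $\gamma$ by $u(x)\gamma$. Our requirements are therefore finitely many non-empty Zariski open conditions on $(\gamma,\sigma\gamma)$.
\end{proof}

From now on all chains in $\Gamma$ have entries in $S$. Given a partner of $g(n)$, with cusps $a_i$, define
\[
h_i=u(-y_{i-1})D(r_i)u(y_{i-1}')\tau_{a_i}^{-1}\in G,\qquad\xi_i=h_i\Gamma'\in G/\Gamma'.
\]
By \eqref{equation:partner} we have $u(z_i)D(r_i)=D(r_i)u(z_i')$ and $w(c_i)D(r_{i+1})=D(r_i)w(c_i')$ in $G$. Hence
\[
u(n_i)b_ih_{i+1}=h_i\cdot\tau_{a_i}u(m_i)b_i'\tau_{a_{i+1}}^{-1}.
\]
It follows that $h_1^{-1}g(n)h_1$ is the element of $\Gamma'$ represented by the partner, and that
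\begin{equation}\label{equation:walk}
\xi_i=u(n_i)b_i\,\xi_{i+1},\qquad u(r_i)\xi_i=\xi_i.
\end{equation}
The coset $\xi_i$ depends only on $b_{i-1}$, $r_i$ and the class of $b_{i-1}'$. Applying $\sigma$ to \eqref{equation:partner} yields
\begin{equation}\label{equation:invariants}
\theta_i=r_i\theta_i',\qquad (c_i')^2\theta_i'\theta_{i+1}'=c_i^2\theta_i\theta_{i+1},\qquad
\Bigl|\frac{\sigma(c_i')}{c_i'}\Bigr|=\Bigl|\frac{\sigma(c_i)}{c_i}\Bigr|.
\end{equation}

Call a partner \textit{$X$-small} if $|c_{j-1}'|\le X$ and $|c_j'|\le X$ for some $j$.

\begin{proposition}\label{proposition:small}
For each $\varepsilon>0$ there is an $X$ with the following property. For every chain in $S$ of sufficiently large length $k$, the proportion of $n\in\B$ for which $g(n)$ has a partner that is not $X$-small is at most $\varepsilon^k$.
\end{proposition}

\begin{proof}
In this proof the constants $C_1,C_2$ depend only on $S$, $\Gamma'$ and $\sigma$. Choose $c_0\in(0,1]$ so that $|b'|:=|c(b')|/c_0\ge1$ for all connections of $\Gamma'$.

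Fix the classes of $b_1',\dots,b_k'$ and put $W=\prod|b_i'|$. These classes determine the $r_i$ by \eqref{equation:invariants}. The equation $z_i=r_iz_i'$ leaves at most $N_i/|r_i|+1\le2N_i/|r_i|$ values for $n_i$. Since $\prod|r_i|=\prod|c_i'/c_i|$, the proportion of $n\in\B$ having a partner with the given classes is at most $C_1^k/W$.

We now sum over the classes. Apply Lemma \ref{lemma:sparse} to $\Gamma'$ with the constant $\min_{b\in S}|\sigma(c(b))/c(b)|$, and let $\delta$ be the resulting exponent. If the partner is not $X$-small, then $W\ge X^{k/2}$. There is an index $j$ with $|b_j'||b_{j+1}'|\le W^{2/k}$. For $k\ge12/\delta$ it follows that
\[
W^{-1}\le X^{-\delta k/4}\,|b_j'|^{-3}|b_{j+1}'|^{-3}\prod_{i\ne j,j+1}|b_i'|^{-1+\delta}.
\]
By the second relation in \eqref{equation:invariants}, the classes of $b_{i-1}'$ and $b_i'$ determine $\theta_{i+1}'$, and hence $\alpha(b_{i+1}')$. We may therefore sum successively over $b_{j-1}',b_{j-2}',\dots,b_{j+2}'$ by Lemma \ref{lemma:sparse}. The sums over $b_j'$ and $b_{j+1}'$ converge by the estimate in Section \ref{section:notation}. The total proportion is at most $kC_2^kX^{-\delta k/4}$, which is at most $\varepsilon^k$ when $X$ is large.
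\end{proof}

The integrality of traces allows us to pass from a bound at one place in the chain to a bound at every place.

\begin{proposition}\label{proposition:finite}
For each $X$, the cosets $\xi_i$ arising from all $X$-small partners, for all chains in $S$, form a finite set.
\end{proposition}

\begin{proof}
Suppose that $|c_{j-1}'|,|c_j'|\le X$. There are finitely many possibilities for the classes of $b_{j-1}'$ and $b_j'$, hence for $r_j=\theta_j/\theta_j'$, and hence for $\xi_j$. By \eqref{equation:walk}, every $h_i$ can be written as $\gamma h\gamma'$, with $\gamma\in\Gamma$, $\gamma'\in\Gamma'$, and $h$ in a fixed finite set.

Let $\Lambda=\Z[\Gamma]$ and $\Lambda'=h\Z[\Gamma']h^{-1}$. These groups are finitely generated. So there is an integer $M>0$, depending only on $h$, which kills the torsion of both $(\Lambda+\Lambda')/\Lambda$ and $(\Lambda+\Lambda')/\Lambda'$. Put $E=u(1)-1\in\Z[\Gamma]$ and $E_a=\tau_aE\tau_a^{-1}\in\Z[\Gamma']$. The identity $h_iE_{a_i}h_i^{-1}=r_iE$ says that
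\[
r_i\,\gamma^{-1}E\gamma=h\gamma'E_{a_i}\gamma'^{-1}h^{-1}.
\]
Hence $Mr_iE\in\Z[\Gamma]$ and $Mr_i^{-1}E_{a_i}\in\Z[\Gamma']$. This bounds the denominators of both $r_i$ and $r_i^{-1}$, so all of the $r_i$ lie in a fixed finite set. By \eqref{equation:partner} the $c_i'$ are bounded, and the proposition follows.
\end{proof}

\subsection{A rigidity theorem}

\begin{theorem}\label{theorem:rigidity}
Let $\Gamma,\Gamma_1',\dots,\Gamma_s'$ be $\sigma$-contracting lattices, with $\Gamma$ non-cocompact. Every coset of a finite index subgroup of $\Gamma$ contains hyperbolic elements $g$ of arbitrarily large length with the following property. If $\gamma'\in\Gamma_j'$ has the same length as $g$, then there is an $h\in G$ such that $h\gamma'h^{-1}=g^{\pm1}$ and $\Gamma\cap h\Gamma_j'h^{-1}$ has finite index in both groups.
\end{theorem}

\begin{proof}
We may assume that the subgroup $\Gamma_0$ in question is normal. Let $q$ be the order of $u(1)$ in $\Gamma/\Gamma_0$. Choose $X$ so that Proposition \ref{proposition:small} holds for every $\Gamma_j'$ with $\varepsilon=1/(2q)$. Let $\Xi$ be the finite subset of the disjoint union of the spaces $G/\Gamma_j'$ given by Proposition \ref{proposition:finite}. By \eqref{equation:walk} there is a positive multiple $Q$ of $q$ such that $u(Q)$ fixes $\Xi$ pointwise.

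Call the elements $u(a)b$, with $a\in\Z$ and $b\in S$, \textit{letters}. We claim that there are letters $e_1,\dots,e_t$ such that for each $\xi\in\Xi$ with infinite $\Gamma$-orbit, one of the points
\[
e_t\xi,\quad e_{t-1}e_t\xi,\quad\dots,\quad e_1\cdots e_t\xi
\]
lies outside $\Xi$. A finite set which every letter maps into itself is $\Gamma$-invariant. So any point with infinite orbit is carried out of $\Xi$ by some product of letters. We obtain the claim by treating the points of $\Xi$ in turn, each time adding letters on the left. Because $u(Q)$ fixes $\Xi$, the claim remains true if the exponents $a$ in the letters are changed by multiples of $Q$.

The letters generate the finite group $\Gamma/\Gamma_0$ as a semigroup. We may thus extend our word to a word $e_1\cdots e_k$ in the given coset, with $k$ as large as we please. Write $e_i=u(\nu_i)b_i$ and form the box $\B$ for the chain $b_1,\dots,b_k$. Consider the points $n\in\B$ with
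\[
n_i\equiv\nu_i\pmod Q\quad(i\le t),\qquad n_i\equiv\nu_i\pmod q\quad(i>t).
\]
For these, $g(n)$ lies in the given coset. Their proportion tends to $Q^{-t}q^{t-k}$, which exceeds $s(2q)^{-k}$ when $k$ is large. For large $N$ we may therefore choose such an $n$ for which, in every $\Gamma_j'$, the conclusion of Proposition \ref{proposition:partners} holds and all partners are $X$-small. Let $g=g(n)$.

If $\gamma'\in\Gamma_j'$ has the same length as $g$, then a $\Gamma_j'$-conjugate of $\gamma'^{\pm1}$ is represented by a partner, and so equals $h_1^{-1}gh_1$. The cosets $\xi_{t+1},\xi_t,\dots,\xi_1$ of this partner all lie in $\Xi$. By \eqref{equation:walk} and the choice of $e_1,\dots,e_t$, their $\Gamma$-orbit is finite. The stabilizer $\Gamma\cap h_1\Gamma_j'h_1^{-1}$ of $\xi_1$ is therefore a lattice, and so has finite index in both groups.
\end{proof}

Theorem \ref{theorem:simple} is the case $s=1$ and $\Gamma=\Gamma_1'=\Delta^+$, since the commensurator of $\Delta^+$ is $\Delta$.

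\section{A converse to Sunada's theorem}\label{section:converse}

Let $\rho$ be a finite dimensional complex representation of a lattice $\Gamma\subset G$. We define its \textit{twisted length spectrum} to be the function
\[
M_{\Gamma,\rho}(\ell)=\sum_{[\gamma]:\ \ell(\gamma)=\ell}\ell(\gamma_0)\tr\rho(\gamma),
\]
where $[\gamma]$ runs over hyperbolic conjugacy classes and $\gamma_0$ generates the centralizer $\Gamma_\gamma$. For the trivial representation, $M_{\Gamma,1}$ and the length spectrum determine one another.

Suppose that $\Gamma$ has finite index in a discrete group $\Delta\subset G$, and let $\chi$ be the character of $\Delta$ induced from $\rho$. For a hyperbolic $\delta\in\Delta^+$, the orbits of $\Delta_\delta$ on the fixed points of $\delta$ in $\Delta/\Gamma$ correspond to the classes $[\gamma]$ of $\Gamma$ lying in the class of $\delta$. The orbit corresponding to $[\gamma]$ has $[\Delta_\gamma:\Gamma_\gamma]$ elements. This gives the usual induction formula
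\begin{equation}\label{equation:induction}
M_{\Gamma,\rho}(\ell)=\sum_{[\delta]:\ \ell(\delta)=\ell}\frac{\ell(\delta_0)}{[\Delta_\delta:\Delta^+_\delta]}\,\chi(\delta),
\end{equation}
where $[\delta]$ runs over the $\Delta$-conjugacy classes of hyperbolic elements of $\Delta^+$, and $\delta_0$ generates $\Delta_\delta^+$. Note that $\chi$ vanishes outside $\Delta^+$.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
The stated conditions are sufficient by \eqref{equation:induction}.

Suppose that $\Gamma_1$ and $\Gamma_2$ have the same length set, as they do if they have the same length spectrum. They then have the same hyperbolic traces. The other traces of $\Gamma_2$ are sums of roots of unity, so $\Gamma_2$ is contracting for the same $\sigma$ as $\Gamma_1$. By Theorem \ref{theorem:rigidity} we may conjugate $\Gamma_2$ so that it is commensurable with $\Gamma_1$. It is then contained in $\Delta^+$.

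Choose a normal subgroup $\Delta_0$ of finite index in $\Delta$ which is contained in $\Gamma_1\cap\Gamma_2$. Given $\delta\in\Delta^+$, take $g\in\delta\Delta_0$ as in Theorem \ref{theorem:simple}. Only the classes of $g$ and $g^{-1}$ contribute to \eqref{equation:induction} at $\ell=\ell(g)$, and $\chi_{\Gamma_i}(g^{\pm1})=\chi_{\Gamma_i}(\delta)$. Hence
\[
M_{\Gamma_i,1}(\ell(g))=\kappa\,\chi_{\Gamma_i}(\delta),
\]
with $\kappa>0$ independent of $i$. Equality of the length sets implies that $\chi_{\Gamma_1}(\delta)$ and $\chi_{\Gamma_2}(\delta)$ vanish together. Equality of the length spectra implies that they are equal.
\end{proof}

\begin{corollary}\label{corollary:solitary}
Let $\Delta$ be the commensurator of a non-cocompact contracting lattice.
\begin{enumerate}
\item A lattice which is normal in $\Delta$ is determined up to conjugacy, among all lattices, by its length spectrum.
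\item The lattice $\Delta^+$ is determined up to conjugacy, among all lattices, by its length set.
\end{enumerate}
\end{corollary}

\begin{proof}
A normal subgroup $\Gamma_1$ is the support of $\chi_{\Gamma_1}$. If $\chi_{\Gamma_2}=\chi_{\Gamma_1}$, then $\Gamma_2$ is contained in $\Gamma_1$ and has the same index. This proves (1).

For (2), Theorem \ref{theorem:main} reduces us to a finite index subgroup of $\Delta^+$ whose $\Delta$-conjugates cover $\Delta^+$. We pass to a finite quotient. If $H$ has index at most $2$ in a finite group, then the conjugates in that group of a proper subgroup of $H$ cannot cover $H$. This is Jordan's theorem for index $1$, and a theorem of Saxl \cite{saxl} for index $2$.
\end{proof}

\begin{example}
The Hecke triangle group of signature $(2,q,\infty)$ is a maximal Fuchsian group \cite{singerman}, and is non-arithmetic for integers $q\geq 5$, $q\ne6$. For these $q$ it equals $\Delta^+$, and so no other lattice, up to conjugacy, has the same set of traces.
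\end{example}

\section{Twisted length spectra}\label{section:twisted}

Twisted length spectra are additive in $\rho$, are compatible with induction, and are unchanged when $\rho$ is replaced by its dual. We conclude by showing that for non-arithmetic Teichm\"uller curves these properties account for every linear relation.

\begin{theorem}\label{theorem:twisted}
Let $\Gamma_1,\dots,\Gamma_s$ be non-cocompact, non-arithmetic lattices with modular embeddings. Conjugate them so that any two which are commensurable up to conjugacy have the same commensurator. Let $\rho_j$ be a finite dimensional representation of $\Gamma_j$, let $\chi_j$ be the character it induces on the commensurator of $\Gamma_j$, and let $a_j\in\C$. Then $\sum_ja_jM_{\Gamma_j,\rho_j}=0$ if and only if, for each of the commensurators $\Delta$,
\[
\sum_{j:\ \Gamma_j\subset\Delta}a_j\bigl(\chi_j(\delta)+\chi_j(\delta^{-1})\bigr)=0\qquad\text{for all }\delta\in\Delta.
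\]
\end{theorem}

\begin{proof}
The condition is sufficient by \eqref{equation:induction}. For the converse, fix $\Delta$ and denote the displayed sum by $\psi(\delta)$. It vanishes outside $\Delta^+$.

Choose $\sigma$ to be non-trivial on the invariant trace field of $\Delta^+$. By Proposition \ref{proposition:modular}, $\Delta^+$ is $\sigma$-contracting, and each $\Gamma_j$ either is $\sigma$-contracting or satisfies $|\sigma(t)|=|t|$ for all of its traces. A lattice of the second kind shares no sufficiently large trace with $\Delta^+$. Apply Theorem \ref{theorem:rigidity} to $\Gamma=\Delta^+$, comparing it with itself and with the lattices of the first kind. In every coset of a finite index subgroup we find an element $g$ whose length occurs in $\Delta^+$ only for the $\Delta$-conjugates of $g^{\pm1}$, and occurs in none of the $\Gamma_j$ with a different commensurator. Evaluating the relation at $\ell(g)$ and using \eqref{equation:induction} gives $\psi(g)=0$.

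The $a_j$ and the matrix entries of the induced representations lie in a finitely generated subring of $\C$. The maximal ideals of this ring have finite residue fields and trivial intersection. Modulo any one of them, $\psi$ is constant on the cosets of a finite index subgroup of $\Delta^+$, and so is zero. Hence $\psi=0$.
\end{proof}

\end{document}
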